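\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\renewcommand{\SS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}

\title[Einstein manifolds with generic holonomy and no symmetry]{Positive Einstein Manifolds with Generic Holonomy and No Symmetry}
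\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in every sufficiently large dimension $N$, a closed simply connected Einstein manifold with positive scalar curvature, holonomy $\SO(N)$ and trivial isometry group. More generally, every finite group is the isometry group of such a manifold, and also of a closed non-Einstein shrinking Ricci soliton with generic holonomy. The metrics are multiply warped products over a sphere. They arise from a homogeneous solution of the system obtained when the dimensions of the fibers tend to infinity. We prove that all Jacobi fields of this solution are generated by diffeomorphisms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(M,\bar g)$ be a closed Einstein manifold of dimension $N$, so that $\Ric_{\bar g}=\lambda\bar g$ for a constant $\lambda$. We say that $\bar g$ has \emph{generic holonomy} if its restricted holonomy group is $\SO(N)$. If $\lambda<0$, the isometry group is finite by Bochner's theorem, and every finite group occurs already for hyperbolic manifolds (Belolipetsky--Lubotzky \cite{BL}). If $\lambda>0$, the known constructions rely on special holonomy or on a continuous group of isometries (see Besse \cite{Besse}). This leads to the following existence problem:
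\begin{center}
($\dagger$)\quad is there a closed simply connected Einstein manifold with $\lambda>0$\\ which has generic holonomy and no nonzero Killing field?
\end{center}
The condition on the holonomy excludes K\"ahler--Einstein Fano manifolds, many of which have no Killing field. Simple connectivity excludes finite quotients of manifolds with symmetry. As far as we know, no example for ($\dagger$) has been found in any dimension.

Many positive Einstein metrics with generic holonomy are known. Homogeneous ones were studied variationally by Wang--Ziller \cite{WZ86}. Metrics of cohomogeneity one were found by Page \cite{Page}, B\"ohm \cite{Bohm}, Foscolo--Haskins \cite{FH} and Nienhaus--Wink \cite{NW}, among others. The examples closest to ($\dagger$) are the circle bundles of Wang--Ziller \cite{WZ90} over products of K\"ahler--Einstein manifolds, and the Sasaki--Einstein metrics of Boyer--Galicki--Koll\'ar \cite{BGK}. Their isometry groups can be one-dimensional, but the remaining circle is part of the construction. B\"ohm \cite{Bohm} and L\"u--Page--Pope \cite{LPP} obtained warped products with an arbitrary positive Einstein fiber. There the equation reduces to ordinary differential equations, and the base again carries a continuous symmetry.

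A similar picture holds for \emph{shrinking Ricci solitons}, i.e., solutions of $\Ric_{\bar g}+\bar\nabla^2f=\lambda\bar g$ with $\lambda>0$. The classical closed non-Einstein examples of Koiso \cite{Koiso}, Cao \cite{Cao} and Wang--Zhu \cite{WangZhu} are K\"ahler, and $J\bar\nabla f$ is a nonzero Killing field on each of them.

Our main result answers ($\dagger$) affirmatively and allows us to prescribe the isometry group.

\begin{theo}\label{theo.main}
Let $\Gamma$ be a finite group, possibly trivial. For every sufficiently large $N$ there exist
\begin{enumerate}
\item[(i)] a closed simply connected Einstein $N$-manifold of positive scalar curvature, and
\item[(ii)] a closed simply connected $N$-dimensional shrinking Ricci soliton which is not Einstein,
\end{enumerate}
each with holonomy $\SO(N)$ and with full isometry group isomorphic to $\Gamma$.
\end{theo}

Our metrics are multiply warped products over $\SS^k$. Throughout the paper we fix $k\geq3$ and put
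\[
\lambda=\frac k2,\qquad c=\sqrt{\frac{k-2}{2}}.
\]
When the dimensions of $k+2$ fibers tend to infinity, the Einstein equation becomes the following system for a metric $g$, a function $\phi$ and a map $v:\SS^k\to\RR^{k+1}$:
\begin{equation}\label{eq.limit}
\Ric_g+\nabla^2\phi-dv\cdot dv=\frac k2\,g,\qquad
\Delta_\phi v+kv=0,\qquad
\Delta_\phi\phi+k\phi+k|v|^2=0 .
\end{equation}
Here $\Delta_\phi=\Delta-\langle\nabla\phi,\nabla\,\cdot\,\rangle$ and $dv\cdot dv=\sum_i dv_i\otimes dv_i$. The limit system is invariant under rotations of $v$, although the equations for finite dimensions are not. Thanks to this extra symmetry it has the homogeneous solution
\begin{equation}\label{eq.model}
s_0=(g_0,\,-c^2,\,cx),
\end{equation}
where $g_0$ is the unit round metric and $x$ is the position vector of $\SS^k\subset\RR^{k+1}$. We call a solution of the linearization of \eqref{eq.limit} at $s_0$ a \emph{Jacobi field}.

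\begin{theo}\label{theo.jacobi}
All Jacobi fields of $s_0$ are generated by diffeomorphisms. That is, each of them has the form $(\cL_\xi g_0,\,0,\,c\,\xi)$ for a vector field $\xi$ on $\SS^k$, regarded in the last entry as an $\RR^{k+1}$-valued function.
\end{theo}

The method of proof comes from the work of Ding--Zhang \cite{DZ} on the Lawson--Osserman cone. They wrote the Jacobi operator of the homogeneous link in a frame adapted to the group action, and observed that it commutes with the Laplacian of a round sphere. This reduces its kernel to that of finitely many matrices, and the kernel turns out to consist of symmetries only. We apply the same scheme to $s_0$, where it leads to one $2\times2$ matrix for each degree of spherical harmonics. In \cite{DZ} the conclusion is used to prove rigidity. Here it shows that $s_0$ persists for fibers of large finite dimension.

\begin{theo}\label{theo.warp}
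There is a constant $n_*=n_*(k)$ with the following property. Let $I=\{0,1,\dots,k+1\}$ or $I=\{1,\dots,k+1\}$. For $j\in I$, let $(Z_j,g_{Z_j})$ be a closed simply connected manifold of dimension $n_j\geq n_*$ with $\Ric_{Z_j}=\lambda g_{Z_j}$. Then there are a metric $g$ and functions $u_j$ on $\SS^k$, depending only on the dimensions $n_j$, such that the metric
\begin{equation}\label{eq.warp}
\bar g=g+\sum_{j\in I}e^{2u_j}g_{Z_j}\qquad\text{on}\quad M=\SS^k\times\prod_{j\in I}Z_j
\end{equation}
satisfies the following.
\begin{enumerate}
\item[(a)] If $0\in I$, then $\Ric_{\bar g}=\lambda\bar g$. If $0\notin I$, then $\bar g$ is a shrinking Ricci soliton which is not Einstein.
\item[(b)] The holonomy group of $\bar g$ is $\SO(\dim M)$.
\item[(c)] The Killing fields of $\bar g$ are exactly the sums of Killing fields of the $Z_j$.
\item[(d)] If every $Z_j$ is K\"ahler with $b_2(Z_j)=1$, and the $n_j$ are distinct, then $\Isom(M,\bar g)=\prod_j\Isom(Z_j)$.
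\end{enumerate}
\end{theo}

The base loses all of its symmetry because the warping functions together embed it into Euclidean space. Theorem \ref{theo.main} follows by taking suitable Fano hypersurfaces as fibers. Taking round spheres instead, we get Einstein metrics with generic holonomy and cohomogeneity exactly $k$ on $\SS^k\times\SS^{n_0}\times\dots\times\SS^{n_{k+1}}$.

\begin{rema}
Ricci solitons are known to arise as limits of warped products whose fiber dimension tends to infinity; see Perelman \cite[\S6]{Perelman} and Case \cite{Case}. Up to the potential term, \eqref{eq.limit} is the soliton system of the Ricci flow coupled to a map, studied by List \cite{List} and M\"uller \cite{Muller}. Large multiplicities have also been used to construct minimal hypersurfaces of spheres; see Zhang \cite{Zhang}. Our gauge in \S6 is a variant of DeTurck's \cite{DeTurck}.
\end{rema}

\begin{rema}
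We do not compute $n_*$, and our method says nothing about ($\dagger$) in low dimensions. The restriction $k\geq3$ is needed for the method: if $k=2$, then $c=0$ and $v$ is no longer an embedding.
\end{rema}

\section{Notation and Preliminaries}

We identify vector fields and $1$-forms using the metric, and write $\Delta=\tr\nabla^2$. A dot between two $\RR^m$-valued objects denotes the Euclidean inner product. For a $1$-form $W$, let $\cD W=\frac12\cL_Wg$ be the symmetric part of $\nabla W$. For a symmetric $2$-tensor $h$, put
\[
\beta(h)=\Div h-\tfrac12\,d\tr h,\qquad \beta_\phi(h)=\beta(h)-h(\nabla\phi,\cdot).
\]
The contracted Bianchi identity and the Ricci identity give, for any function $y$,
\begin{gather}
\beta_\phi(\Ric+\nabla^2\phi)=\tfrac12\,d\Delta_\phi\phi,\qquad
\beta_\phi(dy\otimes dy)=(\Delta_\phi y)\,dy,\qquad
\beta_\phi(g)=-d\phi,\label{eq.beta}\\
2\beta(\cD W)=-\nabla^*\nabla W+\Ric(W).\label{eq.betaD}
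\end{gather}

On $(\SS^k,g_0)$ the eigenvalues of $-\Delta$ are $\mu_\ell=\ell(\ell+k-1)$ for $\ell\geq0$. We denote the corresponding eigenspaces by $\mathcal H_\ell$. The first variations of the Ricci tensor and of the Laplacian at $g_0$ in the direction $h$ are (see \cite[Chapter 1.K]{Besse})
\begin{equation}\label{eq.var}
\dot\Ric=\tfrac12\nabla^*\nabla h+kh-(\tr h)g_0+\cD\beta(h),\qquad
\dot\Delta y=-\langle h,\nabla^2y\rangle-\langle\beta(h),dy\rangle .
\end{equation}

We recall the curvature of a multiply warped product \eqref{eq.warp} (see \cite[Chapter 9.J]{Besse} and Dobarro--\"Unal \cite{DU}). Put
\[
S_j=\nabla^2u_j+du_j\otimes du_j .
\]
Let $X,Y$ be tangent to $\SS^k$, let $U,U'$ be tangent to $Z_j$, and let $f$ be a function on $\SS^k$. Then
\begin{equation}\label{eq.warpRic}
\begin{aligned}
(\Ric_{\bar g}+\bar\nabla^2f)(X,Y)&=\Big(\Ric_g-\sum_in_iS_i+\nabla^2f\Big)(X,Y),\\
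(\Ric_{\bar g}+\bar\nabla^2f)(U,U')&=\Big(\lambda e^{-2u_j}-\Delta u_j+\Big\langle\nabla u_j,\nabla\Big(f-\sum_in_iu_i\Big)\Big\rangle\Big)\,\bar g(U,U'),
\end{aligned}
\end{equation}
and the components between different factors vanish. With the convention $(Y\wedge U)\zeta=\bar g(U,\zeta)Y-\bar g(Y,\zeta)U$, the curvature endomorphism of a mixed plane is
\begin{equation}\label{eq.warpR}
\bar R(X,U)=-(S_jX)\wedge U .
\end{equation}

\section{Multiply warped products and the limit system}

We now write the equations in variables that remain regular as $n_j\to\infty$. For $\eps,w\in\RR^{k+2}$, with coordinates indexed by $0,\dots,k+1$, let
\[
P_\eps(w)=\sum_{j=0}^{k+1}P_j,\qquad P_j=\frac{e^{-2\eps_jw_j}-1+2\eps_jw_j}{\eps_j^2}.
\]
This is an entire function of $(\eps,w)$ with $P_0(w)=2|w|^2$ at $\eps=0$; below, $P_j$ always denotes the $j$-th summand. We have
\begin{equation}\label{eq.dP}
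\frac{\partial P_\eps}{\partial w_j}=\frac{2(1-e^{-2\eps_jw_j})}{\eps_j}=4w_j-2\eps_jP_j .
\end{equation}

A \emph{parameter} is a triple $p=(\eps,\delta,Q)\in\RR^{k+2}\times\RR\times\mathrm O(k+2)$. We write $|p|=|\eps|+|\delta|$, and denote the first column of $Q$ by $\theta$. The parameter is \emph{admissible} if
\begin{equation}\label{eq.adm}
\theta_j\eps_j=\delta\qquad\text{for every }j.
\end{equation}
For a triple $s=(g,\phi,v)$ on $\SS^k$, put
\begin{equation}\label{eq.w}
w=Q\binom{-\delta\phi}{v},\qquad V(\phi,v)=P_\eps(w),
\end{equation}
and define
\begin{equation}\label{eq.EFG}
\begin{aligned}
E&=\Ric_g+\nabla^2\phi-\delta^2\,d\phi\otimes d\phi-dv\cdot dv-\lambda g,\\
F&=\Delta_\phi v+\tfrac\lambda2\,\partial_vV,\\
G&=\Delta_\phi\phi+2\lambda\phi+\lambda V.
\end{aligned}
\end{equation}
If $|p|=0$, then $V=2|v|^2$ for every $Q$, and $E=F=G=0$ is the system \eqref{eq.limit}. The triple $s_0$ solves it, because $k-1-c^2=k/2$ and $\Delta x=-kx$.

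For admissible $p$, \eqref{eq.dP} and $\theta\cdot w=-\delta\phi$ give
\begin{equation}\label{eq.theta}
\theta\cdot\nabla P_\eps(w)=-2\delta(2\phi+V),\qquad\text{hence}\qquad \partial_\phi V=2\delta^2(2\phi+V).
\end{equation}

\begin{lemm}\label{lemm.bianchi}
If $p$ is admissible, then every smooth triple $s$ satisfies
\begin{equation}\label{eq.bianchi}
\beta_\phi(E)=\tfrac12\,dG-F\cdot dv-\delta^2G\,d\phi .
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{eq.beta},
\[
\beta_\phi(E)=\tfrac12d\Delta_\phi\phi+\lambda\,d\phi-\delta^2(\Delta_\phi\phi)\,d\phi-\Delta_\phi v\cdot dv .
\]
By the definition of $G$ and \eqref{eq.theta},
\[
\tfrac12dG=\tfrac12d\Delta_\phi\phi+\lambda\,d\phi+\tfrac\lambda2\partial_vV\cdot dv+\lambda\delta^2(2\phi+V)\,d\phi .
\]
Subtracting gives \eqref{eq.bianchi}.
\end{proof}

To the dimensions $(n_j)_{j\in I}$ in Theorem \ref{theo.warp} we attach a parameter as follows. Let $n=\sum_{j\in I}n_j$, and let $\eps_j=n_j^{-1/2}$ for $j\in I$.
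\begin{itemize}
\item If $0\in I$, take $\delta=n^{-1/2}$ and any $Q$ whose first column is given by $\theta_j=\sqrt{n_j/n}$.
\item If $0\notin I$, take $\eps_0=\delta=0$ and let $Q$ be the identity.
\end{itemize}
In both cases $p$ is admissible, and $|p|=O(n_*^{-1/2})$. Here and below, implied constants depend only on $k$.

\begin{lemm}\label{lemm.lift}
Let $p$ be this parameter, and suppose that $s$ solves $E=F=G=0$. Put
\begin{equation}\label{eq.uf}
u_j=\eps_jw_j,\qquad f=\phi+\sum_{j\in I}n_ju_j .
\end{equation}
Then the metric \eqref{eq.warp} satisfies $\Ric_{\bar g}+\bar\nabla^2f=\lambda\bar g$. If $0\in I$, then $f=0$.
\end{lemm}

\begin{proof}
Note that $w_0=0$ when $0\notin I$. So in both cases
\[
\sum_{j\in I}n_j\,du_j\otimes du_j=dw\cdot dw=\delta^2d\phi\otimes d\phi+dv\cdot dv .
\]
Hence the first line of \eqref{eq.warpRic} equals $E+\lambda g=\lambda g$. By \eqref{eq.theta},
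\[
\Delta_\phi w+\tfrac\lambda2\nabla P_\eps(w)=Q\binom{-\delta G}{F}=0 .
\]
Multiplying the $j$-th component by $\eps_j$ and using \eqref{eq.dP}, we get $\lambda e^{-2u_j}-\Delta_\phi u_j=\lambda$. So the second line of \eqref{eq.warpRic} equals $\lambda\bar g(U,U')$. Finally, if $0\in I$, then $\sum_jn_ju_j=\delta^{-1}\,\theta\cdot w=-\phi$.
\end{proof}

\section{The Jacobi operator and frames on the sphere}

In this section and the next, all operators refer to $g_0$. Let $(h,\psi,\eta)$ be a variation of $(g,\phi,v)$ at $s_0$, and let $\dot E,\dot F,\dot G$ be the corresponding variations of \eqref{eq.EFG} with $|p|=0$.

If $e_1,\dots,e_k$ is a local orthonormal frame of $\SS^k$, then $\{x,e_1,\dots,e_k\}$ is an orthonormal frame of the target $\RR^{k+1}$ of $v$. The splitting $\RR^{k+1}=\RR x\oplus T_x\SS^k$ is globally defined and $\mathrm O(k+1)$-equivariant. We have
\begin{equation}\label{eq.frame}
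dx(e_i)=e_i,\qquad x\cdot dx=0,\qquad dx\cdot dx=g_0,\qquad\nabla^2x=-g_0\otimes x .
\end{equation}
In this frame we write
\[
\eta=c\,(\sigma x+\xi),
\]
with a function $\sigma$ and a tangent vector field $\xi$. Since \eqref{eq.limit} is invariant under diffeomorphisms, $(\cL_\xi g_0,0,c\,\xi)$ is a Jacobi field. After subtracting it, we may assume that $\xi=0$.

\begin{lemm}\label{lemm.jacobi}
Let $(h,\psi,c\sigma x)$ be a Jacobi field, and put $\tau=\tr h$. Then
\begin{align}
\tau+\Delta\sigma&=0,\label{J1}\\
\beta(h)+d\psi&=2\,d\sigma,\label{J2}\\
\nabla^*\nabla h+kh-2\tau g_0+4\nabla^2\sigma-2(k-2)\sigma g_0&=0,\label{J3}\\
\Delta\psi+k\psi+k(k-2)\sigma&=0.\label{J4}
\end{align}
\end{lemm}

\begin{proof}
By \eqref{eq.frame}, $(\Delta+k)(\sigma x)=(\Delta\sigma)x+2\nabla\sigma$. Since the function $\phi=-c^2$ is constant, \eqref{eq.var} gives
\[
c^{-1}\dot F=(\tau+\Delta\sigma)\,x+\big(2\nabla\sigma-\beta(h)-\nabla\psi\big).
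\]
The normal and tangential parts of $\dot F=0$ are \eqref{J1} and \eqref{J2}.

The variation of $dv\cdot dv$ is $2c^2\sigma g_0=(k-2)\sigma g_0$. Therefore
\[
\dot E=\tfrac12\nabla^*\nabla h+kh-\tau g_0+\cD\big(\beta(h)+d\psi\big)-(k-2)\sigma g_0-\tfrac k2h .
\]
Substituting \eqref{J2} into $2\dot E=0$ gives \eqref{J3}. Finally, $\dot G=\Delta\psi+k\psi+2kc^2\sigma$, which gives \eqref{J4}.
\end{proof}

\section{Spectra of the Jacobi operator}

The trace of \eqref{J3}, together with \eqref{J1}, is a closed system for $(\tau,\sigma)$:
\begin{equation}\label{eq.L}
L\binom\tau\sigma:=
\begin{pmatrix}-\Delta-k&4\Delta-2k(k-2)\\ 1&\Delta\end{pmatrix}\binom\tau\sigma=0 .
\end{equation}
The operator $L$ commutes with $\Delta$. It acts on $\mathcal H_\ell\oplus\mathcal H_\ell$ by the matrix
\[
L_\ell=\begin{pmatrix}\mu_\ell-k&-4\mu_\ell-2k(k-2)\\ 1&-\mu_\ell\end{pmatrix}.
\]
We have $\det L_\ell=-q(\mu_\ell)$, where
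\[
q(\mu)=\mu^2-(k+4)\mu-2k(k-2).
\]

\begin{proof}[Proof of Theorem \ref{theo.jacobi}]
By \S4, it suffices to show that a Jacobi field of the form $(h,\psi,c\sigma x)$ vanishes. We first check that every $L_\ell$ is invertible.

Case I. For $\ell=0$ we have $q(0)=-2k(k-2)<0$.

Case II. For $\ell=1$ we have $q(k)=-2k^2<0$.

Case III. For $\ell\geq2$ we have $\mu_\ell\geq2k+2$. The polynomial $q$ is increasing for $\mu\geq\frac{k+4}2$, so
\[
q(\mu_\ell)\geq q(2k+2)=(2k+2)(k-2)-2k(k-2)=2(k-2)>0 .
\]

Hence \eqref{eq.L} implies $\tau=\sigma=0$. Then \eqref{J3} reads $\nabla^*\nabla h+kh=0$, and so $h=0$. By \eqref{J2} the function $\psi$ is constant, and by \eqref{J4} it is zero.
\end{proof}

\section{Existence of Einstein metrics and solitons}

Let $\beta_0$ denote the operator $\beta$ of the fixed metric $g_0$. For $s=(g,\phi,v)$, define the $1$-form
\begin{equation}\label{eq.W}
W(s)=-\beta_0(g)-d\phi+6c\;v\cdot dx .
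\end{equation}
It is linear in $s$, and $W(s_0)=0$. We consider the modified operator
\begin{equation}\label{eq.gauge}
\mathcal F_p(s)=\big(E+\cD W,\ \ G,\ \ F-3\,dv(W)\big),
\end{equation}
where $\cD$ and the identification of $W$ with a vector field refer to $g$. The terms $6c\,v\cdot dx$ and $3\,dv(W)$ are not part of the usual DeTurck gauge. They are included to remove the Killing fields of $g_0$ from the kernel.

Fix $\alpha\in(0,1)$. Then $(s,p)\mapsto\mathcal F_p(s)$ is a smooth map from a neighborhood of $s_0$ in $C^{2,\alpha}$, times the space of all parameters, to $C^{0,\alpha}$. If $|p|=0$, then $\mathcal F_p$ does not depend on $Q$, and $\mathcal F_p(s_0)=0$. Let $\mathbf J$ be its derivative at $s_0$.

\begin{lemm}\label{lemm.iso}
The operator $\mathbf J:C^{2,\alpha}\to C^{0,\alpha}$ is an isomorphism.
\end{lemm}

\begin{proof}
Let $\dot W=W(h,\psi,\eta)$. By \eqref{eq.var}, the term $\cD\dot W$ cancels $\cD\beta(h)+\nabla^2\psi$ in $\dot E$. Thus
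\[
\mathbf J(h,\psi,\eta)=\big(\tfrac12\nabla^*\nabla h,\ \Delta\psi,\ \Delta\eta\big)+\text{terms of order at most one}.
\]
So $\mathbf J$ is elliptic of index zero, and it suffices to prove that it is injective.

Suppose $\mathbf J(h,\psi,\eta)=0$. Then $(h,\psi,\eta)$ is smooth, and
\[
\dot E=-\cD\dot W,\qquad \dot G=0,\qquad \dot F=3c\,dx(\dot W).
\]
Parameters with $|p|=0$ are admissible. Linearizing \eqref{eq.bianchi} at the solution $s_0$, we obtain
\[
\beta_0(\dot E)=\tfrac12d\dot G-c\,\dot F\cdot dx,\qquad\text{that is,}\qquad \beta_0(\cD\dot W)=3c^2\dot W.
\]
We have $6c^2-(k-1)=2k-5\geq1$. By \eqref{eq.betaD}, the last equation is $\nabla^*\nabla\dot W+(2k-5)\dot W=0$, and hence $\dot W=0$.

It follows that $(h,\psi,\eta)$ is a Jacobi field. By Theorem \ref{theo.jacobi}, it equals $(2\cD\xi,0,c\,\xi)$ for some $\xi$. Using \eqref{eq.betaD} again,
\[
0=\dot W=-2\beta_0(\cD\xi)+6c^2\xi=\nabla^*\nabla\xi+(2k-5)\xi .
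\]
Therefore $\xi=0$.
\end{proof}

\begin{prop}\label{prop.exist}
There are constants $\kappa,C>0$, depending only on $k$, such that for every admissible $p$ with $|p|\leq\kappa$ the system $E=F=G=0$ has a smooth solution $s$ with
\begin{equation}\label{eq.close}
\|s-s_0\|_{C^{2,\alpha}}\leq C|p| .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lemm.iso} and the implicit function theorem, the equation $\mathcal F_p(s)=0$ has a solution satisfying \eqref{eq.close} for all small $|p|$. The constants are uniform in $Q$ because $\mathrm O(k+2)$ is compact. The system $\mathcal F_p(s)=0$ is quasilinear, and near $s_0$ its principal symbol is close to that of $\mathbf J$. Hence it is elliptic, and $s$ is smooth (see \cite[Chapter 6]{Morrey}).

It remains to show that $W=W(s)$ vanishes when $p$ is admissible. Substitute $E=-\cD W$, $G=0$ and $F=3\,dv(W)$ into \eqref{eq.bianchi}. By \eqref{eq.betaD}, we get
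\[
\nabla^*\nabla W+(6\,dv\cdot dv-\Ric_g)(W)+2\,\cD W(\nabla\phi,\cdot)=0 .
\]
At $s_0$ we have $6\,dv\cdot dv-\Ric=(2k-5)g_0$ and $\nabla\phi=0$. If $\kappa$ is small, \eqref{eq.close} therefore gives $6\,dv\cdot dv-\Ric_g\geq\frac12g$ and $|\nabla\phi|\leq\frac12$. Pairing the equation with $W$ and integrating, we find
\[
0\geq\int_{\SS^k}\Big(|\nabla W|^2+\tfrac12|W|^2-|\nabla W||W|\Big)\vol_g\geq\frac14\int_{\SS^k}|W|^2\vol_g .
\]
So $W=0$, and $\mathcal F_p(s)=0$ reduces to $E=F=G=0$.
\end{proof}

From now on $n_*$ is large, $p$ is the parameter attached to $(n_j)$ in \S3, and $s$ is given by Proposition \ref{prop.exist}. We define $u_j$ and $f$ by \eqref{eq.uf}, and $\bar g$ by \eqref{eq.warp}.

\begin{proof}[Proof of Theorem \ref{theo.warp}(a)]
By Lemma \ref{lemm.lift}, we only need to show that $\bar g$ is not Einstein when $0\notin I$. In this case $w_j=v_j$ for $j\in I$. Let $b\in\RR^{k+1}$ be the unit vector with entries $\sqrt{n_j/n}$. By \eqref{eq.close},
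\[
n^{-1/2}f=n^{-1/2}\phi+b\cdot v=c\,b\cdot x+O(n_*^{-1/2}),
\]
so $f$ is not constant. If $\bar g$ were Einstein, the trace of the soliton equation would show that $\bar\Delta f$ is constant. On a closed manifold this forces $f$ to be constant, which is a contradiction.
\end{proof}

\section{Holonomy and isometry groups}

We first show that the warping functions are nondegenerate.

\begin{lemm}\label{lemm.nondeg}
If $n_*$ is large, then the map $(u_j)_{j\in I}:\SS^k\to\RR^I$ is injective, and there is a point of $\SS^k$ at which every $S_j$ is invertible.
\end{lemm}

\begin{proof}
By \eqref{eq.w} and \eqref{eq.uf}, $v$ is a linear function of $(u_j)_{j\in I}$. By \eqref{eq.close}, $v$ is $C^1$-close to the embedding $cx$, so it is injective. This proves the first assertion.

Write the $j$-th row of $Q$ as $(\theta_j,a_j)$ with $a_j\in\RR^{k+1}$. Then $w_j=a_j\cdot v-\delta\theta_j\phi$. We claim that
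\[
a_j\neq0\qquad\text{and}\qquad\delta\leq n_*^{-1/2}|a_j|\qquad\text{for each }j\in I.
\]
If $0\notin I$, this holds because $\delta=0$ and $|a_j|=1$. If $0\in I$, choose any $i\neq j$. Then $|a_j|^2=1-\theta_j^2\geq\theta_i^2>0$, and $\delta=\theta_i\eps_i$ by \eqref{eq.adm}. This proves the claim.

Let $b_j=a_j/|a_j|$. By the claim and \eqref{eq.close}, we have $w_j/|a_j|=c\,b_j\cdot x+O(n_*^{-1/2})$ in $C^2$. Using \eqref{eq.frame}, we obtain
\begin{equation}\label{eq.Sj}
\frac{S_j}{\eps_j|a_j|}=\frac{\nabla^2w_j+\eps_j\,dw_j\otimes dw_j}{|a_j|}=-c\,(b_j\cdot x)\,g_0+O(n_*^{-1/2}).
\end{equation}
Choose $\rho=\rho(k)>0$ so that, for a unit vector $b$, the band $\{|b\cdot x|<\rho\}$ has less than $\frac1{k+2}$ of the volume of $\SS^k$. Then some point satisfies $|b_j\cdot x|\geq\rho$ for all $j\in I$. At this point every $S_j$ is invertible by \eqref{eq.Sj}, provided that $n_*$ is large.
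\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.warp}(b)]
Take a point of $M$ lying over the point given by Lemma \ref{lemm.nondeg}. The holonomy algebra at this point contains all curvature endomorphisms. By \eqref{eq.warpR}, it thus contains $X\wedge U$ for every $X$ tangent to $\SS^k$ and every $U$ tangent to $\prod_jZ_j$. For orthonormal $X,X'$ and orthonormal $U,U'$ we have
\[
[X\wedge U,X'\wedge U]=\pm X\wedge X',\qquad [X\wedge U,X\wedge U']=\pm U\wedge U' .
\]
Hence the holonomy algebra is the full orthogonal algebra. Since $M$ is simply connected, the holonomy group is $\SO(\dim M)$.
\end{proof}

To control isometries, we use harmonic forms. Orient each $Z_j$, and identify forms on $Z_j$ with their pullbacks to $M$.

\begin{lemm}\label{lemm.split}
Every harmonic form on $Z_j$ is harmonic on $(M,\bar g)$. Moreover, for each $j\in I$, let $\omega_j$ be either the volume form of $Z_j$ or a K\"ahler form for $g_{Z_j}$. If an isometry $\Phi$ of $M$ satisfies $\Phi^*\omega_j=\pm\omega_j$ for all $j$, then
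\[
\Phi=\mathrm{id}_{\SS^k}\times\prod_j\Phi_j\qquad\text{with }\Phi_j\in\Isom(Z_j).
\]
\end{lemm}

\begin{proof}
Let $\omega$ be a harmonic form on $Z_j$. It is closed on $M$. Its Hodge dual on $M$ is
\[
y\,\vol_g\wedge(*_{Z_j}\omega)\wedge\bigwedge_{i\neq j}\vol_{Z_i}
\]
for some function $y$ on $\SS^k$. This form is closed because $dy\wedge\vol_g=0$. So $\omega$ is harmonic on $M$.

The kernel of $\omega_j$ on $M$ is $(TZ_j)^\perp$. Hence $\Phi$ preserves each distribution $TZ_j$, and also their common orthogonal complement $T\SS^k$. It follows that $\Phi$ is a product of diffeomorphisms of the factors. The norm $|\omega_j|_{\bar g}$ is a positive constant times $e^{-(\deg\omega_j)u_j}$, so $\Phi$ preserves each $u_j$. By Lemma \ref{lemm.nondeg}, $\Phi$ acts as the identity on $\SS^k$. Its other components are then isometries of the $Z_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.warp}(c) and (d)]
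Clearly $\prod_j\Isom(Z_j)$ acts on $M$ by isometries. The flow of a Killing field of $M$ acts trivially on cohomology, so it fixes every harmonic form. In particular it fixes each $\vol_{Z_j}$, and (c) follows from Lemma \ref{lemm.split}.

For (d), let $\omega_j$ be the K\"ahler form of $Z_j$. Since $k\geq3$ and the $Z_j$ are simply connected, the K\"unneth formula and Lemma \ref{lemm.split} show that the $\omega_j$ form a basis of the harmonic $2$-forms on $M$. The kernel of $\sum_jt_j\omega_j$ is $T\SS^k\oplus\bigoplus_{t_j=0}TZ_j$. So the nonzero harmonic $2$-forms whose kernel is maximal under inclusion are exactly the nonzero multiples of the individual $\omega_j$. An isometry $\Phi$ must therefore permute the lines $\RR\omega_j$. It preserves each of them, because the ranks $n_j$ are distinct. It also preserves $L^2$ norms, so $\Phi^*\omega_j=\pm\omega_j$. Now (d) follows from Lemma \ref{lemm.split}.
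\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.main}]
Choose $k\in\{3,4\}$ with $k\equiv N\pmod2$. Take $I=\{0,\dots,k+1\}$ for (i), and $I=\{1,\dots,k+1\}$ for (ii). If $N$ is large, we can write
\[
N=k+2\sum_{j\in I}m_j
\]
with distinct integers $m_j$, all larger than any prescribed bound.

By Proposition \ref{prop.fano} below, there are closed simply connected K\"ahler--Einstein manifolds $Z_j$ of complex dimension $m_j$, with positive scalar curvature and $b_2=1$, such that $\Isom(Z_1)\cong\Gamma$ and $\Isom(Z_j)$ is trivial for $j\neq1$. Rescale them to have Einstein constant $\lambda$. By Theorem \ref{theo.warp}(a), (b) and (d), the manifold $(M,\bar g)$ has the required properties.
\end{proof}

\appendix
\section{Fano hypersurfaces with prescribed isometry group}

\begin{prop}\label{prop.fano}
Let $\Gamma$ be a finite group. For every sufficiently large $m$ there is a closed simply connected K\"ahler--Einstein manifold $Z$ of complex dimension $m$, with positive scalar curvature, $b_2(Z)=1$ and $\Isom(Z)\cong\Gamma$.
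\end{prop}

Let $m\geq4$ and $d=m+1$. For a nonsingular form $H$ of degree $d$ on $\CC^{d+1}$, let $Z_H\subset\CC\mathbb P^{d}$ be the Fano hypersurface $\{H=0\}$. Let $H_0$ be the Fermat form, i.e., the sum of the $d$-th powers of the coordinates. We use the following standard facts.
\begin{enumerate}
\item[(F1)] By the Lefschetz theorem, $Z_H$ is simply connected and $\mathrm{Pic}(Z_H)=H^2(Z_H;\mathbb Z)$ is generated by $\mathcal O(1)$.
\item[(F2)] The group $\mathrm{GL}_{d+1}(\CC)$ acts properly, with finite stabilizers, on the set of nonsingular forms. This is the stability of smooth hypersurfaces of degree at least $3$ (Mumford \cite[Chapters 2 and 4]{GIT}). In particular, $Z_H$ has no nonzero holomorphic vector field.
\item[(F3)] The hypersurface $Z_{H_0}$ admits a K\"ahler--Einstein metric (Tian \cite{Tian}). On a Fano manifold without holomorphic vector fields, such a metric persists under small deformations of the complex structure (LeBrun--Simanca \cite{LS}), and it is unique once the Einstein constant is fixed (Bando--Mabuchi \cite{BM}).
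\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop.fano}]
Let $\cG$ be the group of invertible linear and antilinear maps of $\CC^{d+1}$. It acts on forms by $H\mapsto H\circ A^{-1}$ for linear $A$, and by $H\mapsto\overline{H\circ A^{-1}}$ for antilinear $A$. Let $\cG_H$ be the stabilizer of $H$, and let $C_d$ be the group of scalar $d$-th roots of unity.

Suppose that $H$ is close to $H_0$. By (F3), $Z_H$ is K\"ahler--Einstein, and by uniqueness every holomorphic or antiholomorphic automorphism is an isometry. Conversely, since $b_2=1$, every isometry preserves the K\"ahler form up to sign, and so it is holomorphic or antiholomorphic. By (F1), such maps are induced by elements of $\cG$, which we may rescale so that they fix $H$. Hence
\begin{equation}\label{eq.isomZ}
\Isom(Z_H)\cong\cG_H/C_d .
\end{equation}

The Hessian determinant of $H_0$ is a nonzero multiple of a power of the product of the coordinates. It follows that the finite group $\cG_{H_0}$ is generated by coordinate permutations, diagonal matrices of $d$-th roots of unity, and complex conjugation. The tangent space of the orbit of $H_0$ is spanned by the monomials having some exponent at least $d-1$. So the span $\cN$ of the monomials with all exponents at most $d-2$ is a $\cG_{H_0}$-invariant complement. By (F2) and the slice theorem for proper actions \cite{Palais}, for small $K\in\cN$ the group $\cG_{H_0+K}$ equals the stabilizer of $K$ in $\cG_{H_0}$.

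Choose distinct integers $r_\gamma\geq2$ for $\gamma\in\Gamma$, put $r=\sum_\gamma r_\gamma$, and assume $d\geq r+3$. Name the coordinates $z_\gamma$ $(\gamma\in\Gamma)$ and $y_1,y_2,\dots$. Let $\Gamma$ permute the $z_\gamma$ by left multiplication and fix the $y_i$. Let $\mathcal K\subset\cG_{H_0}$ be the subgroup fixing the complex subspace $\cN^\Gamma$ pointwise. Since $\cG_{H_0}$ is finite, a generic $K\in\cN^\Gamma$ has stabilizer exactly $\mathcal K$. By \eqref{eq.isomZ}, it remains to prove the following.

\textbf{Claim.} $\mathcal K=C_d\times\Gamma$.

The inclusion $\supset$ is clear. Let $A\in\mathcal K$. It is linear, because an antilinear map cannot fix both $K$ and $\sqrt{-1}K$ for $K\neq0$. Let $\pi$ be its underlying permutation of the coordinates. The map $A$ fixes the sum over the $\Gamma$-orbit of each monomial in $\cN$, so $\pi$ sends each such monomial to one of its $\Gamma$-translates.

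Applied to $y_1^{d-2}y_i^2$ with $i\neq1$, this shows that $\pi$ fixes every $y_i$. Applied to $y_1^{d-r}\prod_\gamma z_\gamma^{r_\gamma}$, it shows that $\pi\in\Gamma$. After composing with an element of $\Gamma$, we may thus assume that $A$ is diagonal. Then $A$ fixes every monomial in $\cN$. In particular it fixes $y_1^{d-3}y_2^2\,t$ for every coordinate $t$, so all its diagonal entries are equal. Hence $A\in C_d$, which proves the \textbf{Claim}.
\end{proof}

\end{document}
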